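\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\thick}{\mathrm{Thick}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}{Definition}

\begin{document}
\title{Failure of the telescope conjecture on every sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Phi$ be the Bousfield--Kuhn functor at height $n$ and let $V$ be a finite spectrum of type $n$. We prove that for every $k\geq 2$ the telescope of $V$ lies in the thick subcategory generated by $V\wedge\Phi(S^k)$. Consequently $\Phi(S^k)$ is not $K(n)$-local, at any prime and any height $n\geq 2$. The same holds for homogeneous spaces of classical groups other than tori, for finite double suspensions whose reduced $K(n)$-homology has rank at least two, and at almost all primes for any rationally nontrivial simply connected finite complex.
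\end{abstract}

\section{Introduction}

Let $p$ be a prime and $n\geq 1$. If $V$ is a finite complex of type $n$ with a $v_n$ self-map $v$, then every pointed space $X$ has periodic homotopy groups $v^{-1}\pi_*(X;V)$. They are the homotopy groups of $\Phi(X)^V$, where
\[
\Phi\colon \mathcal S_*\to \Sp_{T(n)}
\]
is the Bousfield--Kuhn functor \cite{Bou01,KuhnGuide}. Eldred, Heuts, Mathew and Meier \cite{EHMM} proved that $\Phi$ becomes monadic once the $v_n$-periodic equivalences are inverted, and Heuts \cite{Heuts} identified the algebras over the monad with $T(n)$-local Lie algebras. Thus $\Phi(X)$ is the analogue at height $n$ of Quillen's Lie model of $X$.

Calculations at heights $n\geq2$ concern a different spectrum, namely $L_{K(n)}\Phi(X)$. For odd spheres Behrens and Rezk \cite{BR} express it as topological Andr\'e--Quillen cohomology. At height two Zhu \cite{Zhu} computes its Morava $E$-homology, and Wang \cite{Wang} computes its homotopy groups for $X=S^3$ and $p\geq5$. So there are two competing definitions of unstable periodic homotopy groups, as discussed in \cite{BR,BRsurvey}. We say that the \emph{telescope conjecture holds for $X$} if they agree, that is, if $\Phi(X)$ is $K(n)$-local.

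Burklund, Hahn, Levy and Schlank \cite{BHLS} disproved the stable telescope conjecture for $n\geq 2$. Since $\Phi\Omega^\infty\simeq L_{T(n)}$, the conjecture then fails for certain infinite loop spaces. Sections of the stabilization map, of the kind constructed by Bousfield and Kuhn, transfer the failure to spheres of dimension large compared with $n$ and $p$. That argument does not apply to $S^2$ or $S^3$, nor to any fixed sphere at large heights. Our main result is that all of stable $v_n$-periodic homotopy theory can be recovered from each of these spaces.

Call a compact connected Lie group \emph{classical} if all its simple factors are of type $A$, $B$, $C$ or $D$.

\begin{thm}\label{thm:main}
Let $X$ be one of the following.
\begin{itemize}\itemsep 0pt
\item[(a)] A sphere $S^k$ with $k\geq2$. More generally, the top space of a tower of fibrations $X_r\to\cdots\to X_0=*$ whose fibers are homogeneous spaces $G_i/H_i$, with $G_i$ and $H_i$ classical, and are not all tori.
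\item[(b)] The double suspension of a finite complex, with $\dim_{K(n)_*}\widetilde{K(n)}_*X\geq2$.
\item[(c)] A simply connected finite complex with $\widetilde H_*(X;\Q)\neq0$, provided $p$ lies outside a finite set of primes depending only on $X$.
\end{itemize}
Then for every finite type $n$ spectrum $V$, the spectrum $L_{T(n)}V$ can be built from $V\wedge\Phi(X)$ by finitely many shifts, cofibers and retracts. In particular, if $n\geq2$ the telescope conjecture fails for $X$, and the map
\[
v^{-1}\pi_*(X;V)\longrightarrow \pi_*\big(L_{K(n)}\Phi(X)\big)^V
\]
is not an isomorphism for any type $n$ complex $V$ with a $v_n$ self-map $v$.
\end{thm}

For instance, the groups computed by Wang are not, through the comparison map, the homotopy groups of $\Phi(S^3)$. The theorem also transfers lower bounds from stable to unstable homotopy groups.

\begin{cor}\label{cor:rank}
Let $X$ be as in Theorem \ref{thm:main}. If some homotopy group of $L_{T(n)}V$ is infinite, then the numbers $\dim_{\mathbb F_p}(\pi_iX\otimes\mathbb F_p)$, $i\geq2$, are unbounded.
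\end{cor}

The proof has two steps. An application of the nilpotence theorem reduces the problem to finding a map from $\Phi(X)$ to a dualizable spectrum that is nonzero in Morava $K$-theory. In case (a) the spectrum $\Phi(X)$ is itself dualizable, and the main point is to rule out that it is $K(n)$-acyclic. We do so by computing an Euler characteristic of its Morava $E$-cohomology. For $G/H$ the answer is
\[
-\big(N(G)-N(H)\big)\prod_{i=1}^{n-1}(1-p^i),
\]
where $N$ denotes the number of positive roots.

The theorem falls short of a statement about all finite complexes. We do not know whether its conclusion holds at every prime for every simply connected finite complex with nonzero reduced $K(n)$-homology. The failure of $K(n)$-locality also rests on \cite{BHLS}, although the statement about thick subcategories does not.

Section 2 collects what we need about the spectra $\Phi(S^k)$, Section 3 contains the nilpotence argument, and Section 4 proves Theorem \ref{thm:main}. Spectra are $p$-local. We write $L$ for $L_{T(n)}$, and $\otimes$, $\one$ and $D$ for the tensor product, unit and duality of $\Sp_{T(n)}$. The symbol $\wedge$ is the ordinary smash product, and $\thick(Z)$ is the thick subcategory generated by $Z$.

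\section{The spectra $\Phi(S^k)$}

We use the following properties of $\Phi$, for which see \cite{KuhnGuide}. It preserves fiber sequences, vanishes on spaces with finitely many nonzero homotopy groups, and inverts $p$-local equivalences of simply connected spaces. There is a natural equivalence $\Phi\Omega^\infty\simeq L$. If $B$ is a finite type $n$ space with a $v_n$ self-map $v$, a pointed map $B\to Y$ determines an element of
\[
v^{-1}\pi_0(Y;B)\cong[\Sigma^\infty B,\Phi(Y)].
\]
For $Y=\Omega^\infty F$ this element is the adjoint map $\Sigma^\infty B\to F$ followed by localization.

For $m\geq2$ let $\Pi_m$ be the poset of partitions of $\{1,\dots,m\}$ other than the discrete and indiscrete ones. Let $K_m$ be the reduced suspension of the unreduced suspension of $|\Pi_m|$, and put $K_1=S^0$. Write $\rho$ for the real permutation representation of $\Sigma_m$ and $\bar\rho$ for its reduced summand. The $m$th layer of the Goodwillie tower of the identity at $S^q$ is the infinite loop space of
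\[
\mathbb D_m(S^q)=(K_m^\vee\wedge S^{q\rho})_{h\Sigma_m},
\]
where $K_m^\vee$ is the Spanier--Whitehead dual \cite{Johnson,AM}. The double suspension $S^q\to\Omega^2S^{q+2}$ induces a map of towers. On layers it is the map
\begin{equation}\label{eq:susp}
\mathbb D_m(S^q)\longrightarrow\Sigma^{-2}\mathbb D_m(S^{q+2})=(K_m^\vee\wedge S^{q\rho}\wedge S^{2\bar\rho})_{h\Sigma_m}
\end{equation}
given by the diagonal $S^2\to S^{2\rho}$, or equivalently by the inclusion $S^0\to S^{2\bar\rho}$.

\begin{thm}[Arone--Mahowald \cite{AM}]\label{thm:AM}
For $q$ odd, the map from $S^q$ to stage $p^n$ of its Goodwillie tower is a $v_n$-periodic equivalence. Hence $\Phi(S^q)$ has a finite filtration with quotients $L\mathbb D_m(S^q)$ for $1\leq m\leq p^n$.
\end{thm}

\begin{cor}\label{cor:dual}
For $q$ odd, $\Phi(S^q)$ is dualizable in $\Sp_{T(n)}$.
\end{cor}

\begin{proof}
It suffices to show that $L(F_{hG})$ is dualizable when $F$ is a finite spectrum with an action of a finite group $G$. Kuhn \cite{KuhnTate} proved that the norm map identifies homotopy orbits and homotopy fixed points of finite groups in $\Sp_{T(n)}$. So for $Y\in\Sp_{T(n)}$ the function spectrum from $L(F_{hG})$ to $Y$ is
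\[
(F^\vee\wedge Y)^{hG}\simeq L(F^\vee\wedge Y)_{hG}.
\]
This preserves colimits in $Y$. The canonical map to it from $D(L(F_{hG}))\otimes Y$ is an equivalence for $Y=\one$, and therefore for all $Y$.
\end{proof}

Let $E$ be Morava $E$-theory at height $n$. The localization of $E^0$ at the prime ideal $(p)$ is a discrete valuation ring. We write $\nu$ for its valuation and $\mathbb K$ for its fraction field. If $Z$ is dualizable then $K(n)_*Z$ has finite rank, so $E^0Z$ and $E^1Z$ are finitely generated $E^0$-modules \cite[Section 8]{HoveyStrickland}.

\begin{defn}
A dualizable $T(n)$-local spectrum $Z$ is \textbf{generically trivial} if $\mathbb K\otimes_{E^0}E^*Z=0$. In that case we put
\[
\chi(Z)=\operatorname{length}\,(E^0Z)_{(p)}-\operatorname{length}\,(E^1Z)_{(p)},
\]
where the subscript denotes localization at the prime ideal $(p)\subset E^0$.
\end{defn}

Generically trivial spectra form a thick subcategory, and $\chi$ is additive in cofiber sequences. If $\chi(Z)\neq0$, then $K(n)_*Z\neq0$, because $E$ is $K(n)$-local.

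\section{Thick subcategories and the nilpotence theorem}

In this section $V$ is a finite spectrum of type $n$. The object $LV=V\wedge\one$ is a compact generator of $\Sp_{T(n)}$. The compact objects therefore form $\thick(LV)$. They are dualizable, and they are closed under duality and under tensoring with dualizable objects.

\begin{defn}
A $T(n)$-local spectrum $Z$ is \textbf{generating} if $LV\in\thick(V\wedge Z)$ for every finite type $n$ spectrum $V$.
\end{defn}

Shifts of a generating spectrum are generating, and so is any spectrum with a generating retract. We need two theorems from stable homotopy theory.

\begin{thm}[Hopkins--Smith {\cite[Theorem 3]{HS}}]\label{thm:nilp}
An element in the homotopy of a $p$-local ring spectrum is nilpotent if its $K(j)$-Hurewicz image vanishes for all $0\leq j\leq\infty$.
\end{thm}

\begin{thm}[Burklund--Hahn--Levy--Schlank \cite{BHLS}]\label{thm:BHLS}
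For every prime $p$ and every $n\geq2$, the spectrum $LV$ is not $K(n)$-local.
\end{thm}

The following criterion adapts the way in which Hopkins and Smith deduce their thick subcategory theorem from nilpotence. No finiteness is assumed of $Z$.

\begin{prop}\label{prop:crit}
Let $f\colon Z\to Z'$ be a map in $\Sp_{T(n)}$ with $Z'$ dualizable and $K(n)_*f\neq0$. Then $Z$ is generating.
\end{prop}

\begin{proof}
The object $Z$ is a filtered colimit of compact objects, and $K(n)_*$ preserves filtered colimits in $\Sp_{T(n)}$. Choose a compact $A$ and a map $A\to Z$ whose composite with $f$ is nonzero on $K(n)_*$. The adjoint composite
\[
u\colon\one\longrightarrow DA\otimes Z\longrightarrow DA\otimes Z'
\]
is nonzero on $K(n)_*$, and hence injective. Its fiber $i\colon I\to\one$ has dualizable source and satisfies $K(n)_*i=0$.

We claim that $V\wedge i^{\otimes m}$ is null for some $m$. Consider the ring spectrum
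\[
R=\bigvee_{m\geq0}V\wedge V^\vee\wedge(DI)^{\otimes m},
\]
where the wedge is formed in spectra. The map $V\wedge i$ defines an element $x\in\pi_0R$ in the summand $m=1$, and $x^m$ corresponds to $V\wedge i^{\otimes m}$. For $j<n$ we have $K(j)_*R=0$ because $V$ has type $n$. For $n<j\leq\infty$ we have $K(j)_*R=0$ because $T(n)$-local spectra are modules over the $K(j)$-acyclic ring spectrum $L_n^fS^0$. Finally, $K(n)_*(Di)$ is the dual of $K(n)_*i$, so the $K(n)$-Hurewicz image of $x$ is zero. Theorem \ref{thm:nilp} proves the claim.

Now put $\mathcal T=\thick(V\wedge Z)$. It contains $B\otimes Z$ for every compact $B$. For each $j\geq0$ the map $(V\wedge I^{\otimes j})\otimes u$ factors through
\[
(V\wedge I^{\otimes j}\otimes DA)\otimes Z\in\mathcal T,
\]
so it is zero in the Verdier quotient by $\mathcal T$. Its fiber $V\wedge I^{\otimes(j+1)}\to V\wedge I^{\otimes j}$ is therefore a split epimorphism in the quotient. It follows that the null map $V\wedge I^{\otimes m}\to LV$ is a split epimorphism in the quotient. Hence $LV\in\mathcal T$.
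\end{proof}

\section{The telescope conjecture fails unstably}

To apply Proposition \ref{prop:crit} in case (a) we must show that $\Phi(X)$ is not $K(n)$-acyclic. This will follow from the next result, whose proof we postpone to the end of the section. Put
\[
c_n=-\prod_{i=1}^{n-1}(1-p^i),
\]
so that $c_1=-1$.

\begin{prop}\label{prop:euler}
For every $k\geq1$ the spectrum $\Phi(S^k)$ is dualizable and generically trivial, and $\chi(\Phi(S^k))=\lfloor k/2\rfloor\,c_n$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We show in each case that $\Phi(X)$ is generating. The remaining assertions then follow. Indeed, if the displayed map in the theorem were an isomorphism, then $V^\vee\wedge\Phi(X)$ would be $K(n)$-local. Since $K(n)$-local spectra form a thick subcategory, $L(V^\vee)$ would be $K(n)$-local too, contrary to Theorem \ref{thm:BHLS}.

\medskip
\emph{Case (a).} For a compact connected Lie group $G$ let $N(G)$ be its number of positive roots. Each of the homogeneous spaces
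\[
SU(m)/SU(m-1),\qquad Sp(m)/Sp(m-1),\qquad SO(m+1)/SO(m)
\]
is a sphere $S^k$, and in each case the values of $N$ on the two groups differ by $\lfloor k/2\rfloor$. The functor $\Phi$ preserves products and fiber sequences, inverts coverings and vanishes on tori. So Proposition \ref{prop:euler} shows that for classical $G$ the spectrum $\Phi(G)$ is dualizable and generically trivial, with $\chi(\Phi(G))=N(G)c_n$. Consequently $\Phi(X)$ is dualizable and generically trivial, and
\[
\chi(\Phi(X))=c_n\sum_{i=1}^r\big(N(G_i)-N(H_i)\big).
\]

We check that the sum is positive. Let $H\subset G$ be a closed connected subgroup, and choose maximal tori $T_H\subset T_G$. Then $H\cap T_G=T_H$, since $T_H$ is its own centralizer in $H$. Thus $H/T_H$ is a closed submanifold of $G/T_G$, and comparing dimensions gives $N(H)\leq N(G)$. If equality holds, the two flag manifolds coincide. Their second homotopy groups show that $H$ and $G$ have the same semisimple rank. The commutator subgroups of $H$ and $G$ then have the same dimension, so they are equal and $G/H$ is a torus.

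By hypothesis some fiber is not a torus. Hence $\chi(\Phi(X))\neq0$ and $K(n)_*\Phi(X)\neq0$. Now apply Proposition \ref{prop:crit} to the identity of $\Phi(X)$.

\medskip
\emph{Case (b).} Write $X=\Sigma A$ with $A=\Sigma W$. Let $w\colon A^{\wedge m}\to\Omega X$ be the left-normed iterated Samelson product. The ring spectrum $\Sigma^\infty_+\Omega X$ is the tensor algebra on $\Sigma^\infty A$, and we let $h$ be its projection to $\Sigma^\infty A^{\wedge m}$. The reduced diagonal of $A$ is null, so $h\circ\Sigma^\infty w$ is the iterated commutator in the tensor algebra.

This map is nonzero on $K(n)$-homology. For $p$ odd, choose linearly independent homogeneous classes $x,y\in\widetilde{K(n)}_*A$. The word $x\otimes y^{\otimes(m-1)}$ occurs in $[\cdots[[x,y],y],\dots,y]$ with coefficient one. For $p=2$ the transposition acts on $K(n)$-homology by
\[
x\otimes y\longmapsto y\otimes x+v_n\,Qy\otimes Qx
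\]
for an operation $Q$ with $Q^2=0$ \cite{Wurgler}. Filter $\widetilde{K(n)}_*A$ by the subspace $\ker Q$. The second term vanishes on the associated graded, and the same argument applies there.

Choose a finite type $n$ spectrum $U$. The evaluation map $U\wedge U^\vee\to S^0$ is surjective on $K(n)_*$. For large $m$ its $m$-fold suspension is realized by a map of spaces $B_0\to S^m$, where $B_0$ admits a $v_n$ self-map. Then $B=B_0\wedge W^{\wedge m}$ is a finite type $n$ space with a $v_n$ self-map, and $B\to A^{\wedge m}$ is surjective on $K(n)$-homology. The maps
\[
B\longrightarrow A^{\wedge m}\xrightarrow{\ w\ }\Omega X\xrightarrow{\ h\ }\Omega^\infty\Sigma^\infty A^{\wedge m}
\]
give maps $\Sigma^\infty B\to\Phi(\Omega X)\to L\Sigma^\infty A^{\wedge m}$ whose composite is nonzero on $K(n)_*$. The target is dualizable, so Proposition \ref{prop:crit} applies to $\Phi(\Omega X)=\Sigma^{-1}\Phi(X)$.

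\medskip
\emph{Case (c).} We split off a sphere at large primes, in the manner of McGibbon and Wilkerson \cite{MW}. First replace $X$ by the principal torus bundle classified by a basis of $H^2(X;\Z)$. This does not change $\Phi(X)$, and the new space is finite, simply connected and rationally $2$-connected. It is rationally nontrivial, because the classifying space of a nontrivial torus has infinite-dimensional rational cohomology.

Let $d\geq3$ be the lowest positive degree in which $X$ has rational homology, and choose a rationally essential map $S^d\to X$. Put $Y=S^d$ if $d$ is odd and $Y=BSU(d/2)$ if $d$ is even. The rationalization of $Y$ has $K(\Q,d)$ as a factor, so there is a map $X\to Y_\Q$ that is essential on $S^d$. As $X$ is finite, this map lifts to $Y[1/M]$ for some positive integer $M$. For even $d$ we loop it and compose with $SU(d/2)\to S^{d-1}$. We obtain a composite
\[
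S^d\to X\to S^d[1/M]\qquad\text{or}\qquad S^{d-1}\to\Omega X\to S^{d-1}[1/M]
\]
of nonzero degree. For all but finitely many $p$ it is a $p$-local equivalence. At these primes a shift of $\Phi(X)$ has a retract $\Phi(S^q)$ with $q\geq3$, which is generating by case (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rank}]
Suppose that the ranks are bounded. The higher homotopy groups of $X$ are finitely generated, so for each $s$ the groups $\pi_i(X;\Z/p^s)$ have order bounded independently of $i$. Realize a high suspension of $V^\vee$ by a space $B$ with a $v_n$ self-map $v$. It is built from finitely many $p$-primary Moore spaces, so the groups $[\Sigma^iB,X]$ also have bounded order. The colimits $v^{-1}\pi_i(X;B)$ are therefore finite. Thus $V\wedge\Phi(X)$ has finite homotopy groups, and so does every spectrum in the thick subcategory it generates, including $LV$.
\end{proof}

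It remains to prove Proposition \ref{prop:euler}. We will use the following lemma. Its proof follows the approach to fixed points of partition complexes by complementation in \cite{AB}.

\begin{lem}\label{lem:part}
Let $A\subset\Sigma_m$ be an abelian subgroup with $r\geq2$ orbits on $S=\{1,\dots,m\}$. Let $C$ be its centralizer, and let $\varepsilon$ be the sign of the action of $C$ on the set of orbits. Then
\[
\big(\widetilde H_*(K_m^A;\Q)\otimes\varepsilon\big)^C=0.
\]
\end{lem}

\begin{proof}
Suppose first that $A$ is trivial, so that $m=r$. The representation $\widetilde H_*(K_r;\Q)\otimes\varepsilon$ is the Lie representation of $\Sigma_r$ \cite{Stanley}. It has no invariants, because the free rational Lie algebra on one generator is one-dimensional.

Now let $A$ be nontrivial. The $A$-invariant partitions of $S$ form a lattice, with least element $\hat0$, greatest element $\hat1$ and proper part $\Pi_m^A$. The partition $\omega$ into orbits lies in the proper part. For an invariant partition $y$, the condition $y\wedge\omega=\hat0$ says that each orbit injects into $S/y$, and the condition $y\vee\omega=\hat1$ says that $S/y$ is transitive. So $y$ is a complement of $\omega$ exactly when each orbit maps bijectively to $S/y$. In particular all complements have the same number of blocks, and they form an antichain, possibly empty.

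By the theorem of Bj\"orner and Walker \cite{BW}, deleting the complements of $\omega$ from $\Pi_m^A$ leaves a contractible poset. This subposet is $C$-invariant. Collapsing it gives a $C$-equivariant isomorphism, up to a shift of degree,
\[
\widetilde H_*(K_m^A;\Q)\cong\bigoplus_y\widetilde H_*\big((\hat0,y);\Q\big)\otimes\widetilde H_*\big((y,\hat1);\Q\big).
\]
Here $y$ runs over the complements and the parentheses denote open intervals.

A complement $y$ identifies $S$ with $(S/y)\times\{1,\dots,r\}$, so its stabilizer in $C$ contains a copy of $\Sigma_r$. This group acts trivially on $(y,\hat1)$ and in the standard way on $(\hat0,y)\cong\Pi_r$, and $\varepsilon$ restricts to its sign character. By the first paragraph, the summand indexed by $y$ has no $\Sigma_r$-invariants after twisting by $\varepsilon$. The $y$-component of a $C$-invariant element would be such an invariant, which proves the lemma.
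\end{proof}

The Thom isomorphism turns the double suspension into an endomorphism of the $E$-cohomology of each Goodwillie layer. We compute its determinant by character theory. The differentials between the layers do not have to be known.

\begin{proof}[Proof of Proposition \ref{prop:euler}]
The James fiber sequence
\[
S^{2l-1}\to\Omega S^{2l}\to\Omega S^{4l-1}
\]
reduces the statement to odd spheres, since $(2l-1)-(l-1)=l$. These have dualizable $\Phi$ by Corollary \ref{cor:dual}, and $\Phi(S^1)=0$. It is therefore enough to show, for odd $q$, that the cofiber $\Gamma$ of
\[
\Phi(S^q)\longrightarrow\Sigma^{-2}\Phi(S^{q+2})
\]
is generically trivial with $\chi(\Gamma)=c_n$. By Theorem \ref{thm:AM}, $\Gamma$ has a finite filtration whose quotients are the localized cofibers $\Gamma_m$ of the maps \eqref{eq:susp}, for $2\leq m\leq p^n$. The map for $m=1$ is an equivalence.

Put $M_m^*=E^*\mathbb D_m(S^q)$. The representation $2\bar\rho=\bar\rho\otimes\mathbb C$ is complex. Under the Thom isomorphism, \eqref{eq:susp} induces multiplication on $M_m^*$ by its Euler class $e\in E^0(B\Sigma_m)$.

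Suppose that an endomorphism of a finitely generated module over a discrete valuation ring is invertible over the fraction field. Then the length of its cokernel minus the length of its kernel is the valuation of its determinant over that field. So if $e$ acts invertibly on $\mathbb K\otimes M_m^*$, the long exact sequence shows that $\Gamma_m$ is generically trivial and that
\begin{equation}\label{eq:det}
\chi(\Gamma_m)=\nu(\delta_m),\qquad
\delta_m=\frac{\det(e\mid\mathbb K\otimes M_m^1)}{\det(e\mid\mathbb K\otimes M_m^0)}.
\end{equation}

Let $\overline{\mathbb K}$ be an algebraic closure of $\mathbb K$. Identify the $p$-power torsion points of the formal group of $E$ over $\overline{\mathbb K}$ with $\Lambda=\mathrm{Hom}(\Z_p^n,\Q_p/\Z_p)$, and write $x(h)\in\overline{\mathbb K}$ for the coordinate of $h\in\Lambda$. It is nonzero for $h\neq0$. Hopkins, Kuhn and Ravenel \cite[Theorem C]{HKR} construct, for a finite group $G$ and a finite $G$-complex $Y$, a natural isomorphism of $\Z/2$-graded rings
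\[
\overline{\mathbb K}\otimes_{E^0}E^*(Y_{hG})\cong\prod_{[\alpha]}H^*(Y^{\operatorname{im}\alpha};\overline{\mathbb K})^{C(\alpha)}.
\]
The product is over conjugacy classes of homomorphisms $\alpha\colon\Z_p^n\to G$, and $C(\alpha)$ is the centralizer of the image. If a complex representation of $G$ pulls back along $\alpha$ to the sum of the characters $h_1,\dots,h_s\in\Lambda$, then its Euler class acts on the factor $[\alpha]$ by $x(h_1)\cdots x(h_s)$.

To apply this to $M_m^*$, choose a complex representation $U$ of $\Sigma_m$ and a finite pointed $\Sigma_m$-complex $Y$ that is equivariantly $U$-dual to $K_m$. Then $Y^A$ is $U^A$-dual to $K_m^A$ for each subgroup $A$, compatibly with the action of the centralizer \cite[Chapter III]{LMS}. The Thom isomorphism for $U$ identifies $M_m^*$, as an $E^0(B\Sigma_m)$-module, with the reduced Borel $E$-cohomology of $Y\wedge S^{q\rho}$. Centralizers preserve the orientation of the complex vector space $U^A$. So if $A=\operatorname{im}\alpha$ has $r$ orbits, the factor $[\alpha]$ of $\overline{\mathbb K}\otimes M_m^*$ is
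\[
\big(\widetilde H_*(K_m^A;\overline{\mathbb K})\otimes\widetilde H^*(S^{qr};\overline{\mathbb K})\big)^{C(\alpha)}.
\]
Since $q$ is odd, the centralizer acts on the second tensor factor by $\varepsilon$. By Lemma \ref{lem:part} the factor $[\alpha]$ vanishes unless $A$ is transitive.

A transitive abelian group acts regularly. Conjugacy classes of transitive $\alpha$ thus correspond to subgroups $H\subset\Lambda$ of order $m$, where $H$ is the character group of $A$. The pullback of $\bar\rho\otimes\mathbb C$ is the sum of the nontrivial characters in $H$, so $e$ acts on this factor by
\[
e_H=\prod_{0\neq h\in H}x(h)\neq0.
\]
In particular $e$ acts invertibly on $\mathbb K\otimes M_m^*$, and \eqref{eq:det} applies.

For transitive $A$ the centralizer is $A$ itself, and it acts trivially on the fixed points. The invariant partitions form the lattice of subgroups of $A$. Hence the reduced Euler characteristic of $K_m^A$ is the M\"obius number of this lattice, which by P.~Hall's formula \cite{Hall} is
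\[
\mu(H)=\begin{cases}(-1)^jp^{\binom j2}&\text{if }H\cong(\Z/p)^j,\\ 0&\text{if $H$ is not elementary abelian.}\end{cases}
\]
The odd sphere $S^q$ reverses parity, so the factor indexed by $H$ contributes $e_H^{\mu(H)}$ to $\delta_m$. All elementary abelian subgroups of $\Lambda$ lie in $\Lambda[p]\cong(\Z/p)^n$, and so they have order at most $p^n$. We obtain
\[
\prod_{m=2}^{p^n}\delta_m=\prod_{H\subset\Lambda[p]}e_H^{\mu(H)}=\prod_{0\neq h\in\Lambda[p]}x(h)^{\gamma(h)},
\qquad\gamma(h)=\sum_{h\in H\subset\Lambda[p]}\mu(H).
\]

The sum of $\mu(H)$ over all subspaces $H\subset\Lambda[p]$ is zero. The number of $j$-dimensional subspaces not containing $h$ is $p^j\binom{n-1}{j}_p$, where $\binom{n-1}{j}_p$ is the Gaussian binomial coefficient. The Gaussian binomial theorem gives
\[
\gamma(h)=-\sum_{j=0}^{n-1}(-p)^jp^{\binom j2}\binom{n-1}{j}_p=-\prod_{i=1}^{n-1}(1-p^i)=c_n.
\]
Finally, the elements $x(h)$ for $0\neq h\in\Lambda[p]$ are the roots of the Weierstrass polynomial of $[p](x)/x$. Their product is therefore $p$ times a unit of $E^0$. It follows that
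\[
\chi(\Gamma)=\sum_{m=2}^{p^n}\nu(\delta_m)=c_n. \qedhere
\]
\end{proof}

\end{document}
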